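\documentclass[12pt,reqno]{amsart}
\usepackage{mathtools,amssymb,amsthm,esint}
\usepackage[a4paper,margin=2.5cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\ol}{\overline}
\newcommand{\cH}{\mathcal H}
\newcommand{\cB}{\mathcal B}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cP}{\mathcal P}
\newcommand{\cD}{\mathcal D}
\newcommand{\bG}{\mathbf G}
\newcommand{\bF}{\mathbf F}
\newcommand{\bN}{\mathbf N}

\title[Gradient bounds and H\"older exponents for stable solutions]{Stable Solutions of Semilinear Elliptic Equations: Gradient Bounds up to Dimension Six and the Sharp H\"older Exponent in Dimension Nine}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
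We study stable solutions of $-\Delta u=f(u)$, where $f$ may change sign. Huang, Zhou, and Zou recently proved an interior H\"older estimate for $n\le9$, with an exponent that is at most $1/2$ and is very small for $n\ge6$. We prove a $C^{1,\gamma}$ estimate for $n\le6$, and H\"older estimates with exponents $5/6$, $5/8$, and $2\sqrt2-5/2$ for $n=7,8,9$. The right-hand side is the $L^1$ norm of $u$. The constant depends only on $n$ and on a lower bound for $f'(u)$, and on $n$ alone if $f$ is nondecreasing or convex. The dimension six and the exponent in dimension nine are optimal. As an application, we obtain regularity for the MEMS problem up to the optimal dimension six without any Crandall--Rabinowitz condition, answering a question of Bruera and Cabr\'e.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{Background and motivation}

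We consider
\begin{equation}\label{pde}
 -\Delta u=f(u)\qquad\text{in }B_1\subset\RR^n,
\end{equation}
with $f$ locally Lipschitz and of arbitrary sign. Put $f'_-(t)=\liminf_{h\to0}(f(t+h)-f(t))/h$. A solution $u\in C^2(B_1)$ is \emph{stable} if
\[
 Q_u(\xi):=\int_{B_1}\bigl(|D\xi|^2-f'_-(u)\xi^2\bigr)\ge0\qquad\text{for all }\xi\in C_c^\infty(B_1).
\]

The regularity theory of such solutions goes back to Crandall and Rabinowitz \cite{CR}. For $f\ge0$ and $n\le9$, Cabr\'e, Figalli, Ros-Oton, and Serra \cite{CFRS} bounded an interior H\"older norm of $u$ by $\|u\|_{L^1}$, and Cabr\'e \cite{Cab} gave a quantitative proof. The sign condition was relaxed by Peng \cite{Peng}, and removed for $n\le5$ by Peng, Zhang, and Zhou \cite{PZZ}. Finally, Huang, Zhou, and Zou \cite[Thm.\,1.2]{HZZ} proved, for every $f$ and $2\le n\le9$, that
\begin{align}
 [u]_{C^{0,\theta_n}(\ol{B_{1/2}})}&\le C(n)\|Du\|_{L^2(B_{3/4})},\label{hzz1}\\
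 \|u\|_{C^{0,\theta_n}(\ol{B_{1/2}})}&\le C(n)\bigl(\|u\|_{L^1(B_1\setminus B_{3/4})}+\|f^-(u)\|_{L^1(B_1\setminus B_{3/4})}\bigr).\label{hzz2}
\end{align}
Here $f^-=\max\{-f,0\}$, $\theta_2=\theta_3=1/2$, $\theta_4=\sqrt2-1$, and $\theta_5=\sqrt3-3/2$. For $6\le n\le9$ their exponent comes from a long iteration and is less than $1/28$.

Radial solutions are much better behaved. For $f\ge0$, Villegas \cite{Vil12}, refining work of Cabr\'e and Capella \cite{CC}, showed that they satisfy $|u_r|\le Cr^{\alpha_n^*-1}$, where
\[
 \alpha_n^*:=2-\frac n2+\sqrt{n-1}.
\]
This number exceeds $1$ exactly when $n\le6$. Also
\[
 \alpha_7^*=0.949\ldots,\qquad\alpha_8^*=0.645\ldots,\qquad\alpha_9^*=2\sqrt2-\tfrac52=0.328\ldots
\]
For nonradial solutions and general nondecreasing $f$, no comparable estimate seems to be known when $n\ge3$. In the plane, Figalli and Franceschini \cite{FF} proved a $C^{1,1}$ bound for nonnegative, nondecreasing, convex $f$.

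The threshold $n=6$ also governs the MEMS problem, in which $f$ is defined on $[0,1)$ and $\int_0^1f=\infty$. Bruera and Cabr\'e \cite{BC} proved that stable solutions stay away from $1$ when $n\le6$, provided that $\liminf_{t\to1}ff''/(f')^2>1$. They asked whether this Crandall--Rabinowitz condition can be dropped. Peng and Villegas \cite{PV} showed that it can for radial solutions, and left the nonradial case open.

\textbf{In this article}, we raise the exponent in \eqref{hzz1}--\eqref{hzz2} in every dimension $n\le9$, with a constant that depends on a lower bound for $f'_-(u)$. We reach the radial threshold $n=6$ for gradient bounds and the radial exponent for $n=9$, and we answer the question of Bruera and Cabr\'e.

\subsection{Main results}

For $1<\alpha<2$ we write $C^\alpha$ for $C^{1,\alpha-1}$. Set
\begin{equation}\label{alpha}
 \alpha_n=1+\gamma\quad(2\le n\le6),\qquad\alpha_7=\frac56,\qquad\alpha_8=\frac58,\qquad\alpha_9=2\sqrt2-\frac52,
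\end{equation}
where $\gamma\in(0,1/4)$ is an absolute constant fixed in Lemma~\ref{lem:symbol}.

\begin{theorem}\label{thm:main}
Let $2\le n\le9$, let $u\in C^2(B_1)$ be a stable solution of \eqref{pde}, and let $\Lambda\ge0$ satisfy $f'_-(u)\ge-\Lambda$ in $B_1$. Then
\begin{equation}\label{main}
 \|u\|_{C^{\alpha_n}(\ol{B_{1/2}})}\le C(n,\Lambda)\|u\|_{L^1(B_1)}.
\end{equation}
If $n\le6$ and $F'=f$, then also
\begin{equation}\label{mainF}
 [F(u)]_{C^{0,\gamma}(\ol{B_{1/2}})}\le C(n,\Lambda)\|u\|_{L^1(B_1)}^2.
\end{equation}
Moreover, for all $2\le n\le9$,
\begin{equation}\label{mainL}
 [u]_{C^{\alpha_n}(\ol{B_{1/2}})}\le C(n)(1+\Lambda)^{(\alpha_n-\theta_n)/2}\|Du\|_{L^2(B_1)}.
\end{equation}
\end{theorem}

For nondecreasing $f$ we may take $\Lambda=0$, so the constants are dimensional. For arbitrary $f$, estimate \eqref{mainL} improves the modulus of continuity in \eqref{hzz1} at all distances below $(1+\Lambda)^{-1/2}$. The proofs of \eqref{main} and \eqref{mainF} do not rely on \cite{HZZ}.

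The second theorem removes $\Lambda$ for convex nonlinearities, which need not be monotone. It sharpens the H\"older estimate in \cite[Thm.\,1.6]{HZZ} and removes the term $f^-(u)$ from it.

\begin{theorem}\label{thm:convex}
Let $2\le n\le9$ and let $f$ be convex. Then every stable solution $u\in C^2(B_1)$ of \eqref{pde} satisfies
\[
 \|u\|_{C^{\alpha_n}(\ol{B_{1/2}})}\le C(n)\|u\|_{L^1(B_1)}.
\]
The same holds for stable weak solutions $u\in H^1_{\rm loc}(B_1)$ with $f(u),f'_-(u)\in L^1_{\rm loc}(B_1)$.
\end{theorem}

The third result shows what cannot be improved. Both examples are known in essence; see \cite[Exam.\,3.1]{Vil07} and \cite[Thm.\,1.3(i)]{HZZ}.

\begin{theorem}\label{thm:sharp}\leavevmode
\begin{enumerate}
\item[(i)] For $3\le n\le9$ there are smooth stable solutions, with positive, increasing, convex nonlinearities, that converge uniformly in $B_1$ to $-|x|^{\alpha_n^*}$.
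\item[(ii)] For $n\ge2$ there are smooth stable solutions $u_j$, bounded in $H^1(B_1)$, with $f_j'(u_j)\ge-4j^2$ and $[u_j]_{C^\alpha(\ol{B_{1/2}})}\ge c(\alpha)j^{\alpha-1/2}$ for $\alpha\in(0,2)\setminus\{1\}$.
\end{enumerate}
\end{theorem}

\begin{remark}\leavevmode
\begin{enumerate}
\item[(a)] By (i), the exponent $\alpha_9$ is optimal, and no gradient bound holds for $n\ge7$.
\item[(b)] By (ii), no exponent above $1/2$ is possible with a constant that is uniform over all $f$. Thus for $n\le8$ some dependence on $f$ in \eqref{mainL} is necessary. For $n=2,3$ the power of $1+\Lambda$ is optimal.
\item[(c)] By \cite[Prop.\,2.5]{HZZ}, the energy in a ball is controlled by the energy in a surrounding annulus. Hence the right-hand side of \eqref{main} may be replaced by $C(n,\Lambda)\|u\|_{L^1(B_1\setminus B_{3/4})}$, as in \eqref{hzz2}.
\item[(d)] We expect the optimal exponent to be $\alpha_n^*$ for nondecreasing $f$ in every dimension $n\le9$, but we prove this only for $n=9$. We also do not improve $\theta_n$ when the constant must be uniform over \emph{all} $f$. The natural guess for that problem is $\min\{1/2,\alpha_n^*\}$.
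\end{enumerate}
\end{remark}

The last two results are applications.

\begin{theorem}\label{thm:mems}
Let $2\le n\le6$. Let $f\in C^1([0,1))$ be nonnegative and nondecreasing, put $F(t)=\int_0^tf$, and assume $F(1^-)=\infty$.
\begin{enumerate}
\item[(i)] Every stable solution $u\in C^2(B_1)$ with $0\le u<1$ satisfies
\[
 \sup_{B_{1/2}}F(u)\le C(n)\|u\|_{L^1(B_1)}^2.
\]
\item[(ii)] Assume also that $f$ is convex and $f(0)>0$, and let $\Omega$ be a bounded $C^3$ domain. Then the extremal solution $u^*$ of $-\Delta u=\lambda f(u)$ in $\Omega$, $u=0$ on $\partial\Omega$, satisfies $\sup_\Omega u^*<1$.
\end{enumerate}
\end{theorem}

The dimension is optimal, since $1-|x|$ is a stable solution for $f(t)=(n-1)/(1-t)$ when $n\ge7$; see \cite{BC}.

\begin{theorem}\label{thm:liouville}
Let $2\le n\le9$, let $f$ be nondecreasing or convex, and let $u\in C^2(\RR^n)$ be a stable solution in $\RR^n$ with $\fint_{B_R}|u|=o(R^{\alpha_n})$ as $R\to\infty$. Then $u$ is affine if $n\le6$, and constant if $n\ge7$. For $n=9$, the symbol $o$ cannot be replaced by $O$.
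\end{theorem}

\subsection{Strategy of the proofs}

Write $V=f'_-(u)$ and $r=|x|$. The test function $(x\cdot Du)r^{-a/2}$ of \cite{CFRS} controls the radial derivative for all $a$ up to the radial threshold. However, once $a>n-2$, it leaves the tangential energy with the wrong sign. We control that energy with two devices.

The first is a corrector. We test stability with $\Xi-\Psi$, where $\Xi$ is a weighted first derivative of $u$ and $\Psi$ is arbitrary. The terms $V|\Xi|^2$ and $V\Xi\cdot\Psi$ can be rewritten without $V$, because $VDu=-\Delta Du$. If $V\ge0$, the remaining term $V|\Psi|^2$ can be dropped. Optimizing over $\Psi$ gives a quadratic inequality for $u$ in which $f$ does not appear. In Emden--Fowler coordinates it is diagonalized by the Fourier transform and spherical harmonics.

The second device is to let $\Xi$ contain both the radial and the tangential derivatives, and to apply Kato's inequality for a connection that mixes them. With suitable parameters, the resulting symbol has the right sign on every mode. Checking this amounts to the positivity of four explicit cubic polynomials.

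Two ingredients have precedents in \cite{HZZ}. Tangential derivatives serve as test functions in \cite[Lem.\,2.9]{HZZ}, and $x\cdot Du$ is paired with a second test function through $Q_u$ in \cite[Lem.\,2.10]{HZZ}.

\subsection{Organization of the paper}

Section~\ref{sec2} contains the preliminary lemmas and the energy decay estimate. Theorems~\ref{thm:main} and~\ref{thm:sharp} are proved in Section~\ref{sec3}, Theorem~\ref{thm:convex} in Section~\ref{sec4}, and Theorems~\ref{thm:mems} and~\ref{thm:liouville} in Section~\ref{sec5}.

\section{Auxiliary results}\label{sec2}

After a slight dilation, we may assume $u\in C^2(\ol{B_1})$. Then $V=f'_-(u)$ is bounded, and stability holds for compactly supported $H^1$ functions. Moreover, $u\in W^{3,p}_{\rm loc}$ for all $p<\infty$, and $D(f(u))=VDu$ almost everywhere; see \cite[Lem.\,A.3]{CFRS}. We write $D_Tu$ for the component of $Du$ tangent to the spheres $\partial B_r$, and
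\[
 \cD=\int_{B_1}|Du|^2,\qquad q=\frac{n-2}2,\qquad a=n-2+2\alpha,
\]
\[
 d_n(\alpha)=(2-\alpha)(\alpha+n-2)-q^2=n-2+a-\frac{a^2}4.
\]
For $3\le n\le9$, the function $d_n$ is nonnegative on $[0,\alpha_n^*]$ and vanishes at $\alpha_n^*$.

\subsection{Basic estimates and functional inequalities}

The first lemma records the output of the test function of \cite{CFRS}.

\begin{lemma}\label{lem:radial}
Let $3\le n\le9$, $0\le\alpha\le\alpha_n^*$, and $0<\rho\le1/4$. Then
\[
 (n-2)\rho^{-a}\int_{B_\rho}|Du|^2\le2\alpha\int_{B_{1/4}\setminus B_\rho}|D_Tu|^2r^{-a}+C(n)\cD.
\]
\end{lemma}

\begin{proof}
Put $z=x\cdot Du$. By \cite[Lem.\,2.1]{CFRS}, every $\eta\in C_c^{0,1}(B_1)$ satisfies
\[
 0\le\int z^2|D\eta|^2+|Du|^2\bigl((2-n)\eta^2-x\cdot D(\eta^2)\bigr)+2z\,Du\cdot D(\eta^2).
\]
Take $\eta=\chi\max\{r,\rho\}^{-a/2}$, where $\chi$ is a cutoff equal to one on $B_{1/4}$. In $B_\rho$ the integrand is $(2-n)\rho^{-a}|Du|^2$. In $B_{1/4}\setminus B_\rho$ it is $r^{-a}(2\alpha|D_Tu|^2-d_n(\alpha)u_r^2)$. Elsewhere it is at most $C|Du|^2$.
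\end{proof}

The next lemma replaces the sign condition on $f$.

\begin{lemma}\label{lem:L1}
If $V\ge-1$, then $\|f(u)\|_{L^1(B_{1/2})}\le C(n)\cD^{1/2}$.
\end{lemma}

\begin{proof}
Put $w=|Du|$, and take $\zeta\in C_c^\infty(B_1)$ equal to one on $B_{1/2}$. Since $-\Delta\partial_iu=V\partial_iu$, we have
\[
 Q_u(w\zeta)\le\sum_iQ_u(\zeta\partial_iu)=\int w^2|D\zeta|^2.
\]
Also $Q_u(\zeta)\le C$. The Cauchy--Schwarz inequality for the nonnegative form $Q_u$ gives
\[
 \Bigl|\int w\zeta\Delta\zeta+\int Vw\zeta^2\Bigr|=|Q_u(w\zeta,\zeta)|\le C\cD^{1/2}.
\]
As $|V|\le V+2$, it follows that $\|D(f(u))\|_{L^1(B_{1/2})}\le C\cD^{1/2}$. Testing \eqref{pde} with a fixed function in $C_c^\infty(B_{1/2})$ bounds a weighted mean of $f(u)$ by $C\cD^{1/2}$. Poincar\'e's inequality completes the proof.
\end{proof}

We also need Simon's absorption lemma \cite{Simon}. It is stated in \cite[Lem.\,A.4]{CFRS} with the ratio $1/4$, and a covering argument gives the following form.

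\begin{lemma}\label{lem:simon}
Let $S\ge0$ be a function on balls that is subadditive under finite coverings, with $S(B_1)<\infty$. There is $\delta(n)>0$ such that, if
\[
 \rho^{n+2}S(B_{\rho/8}(y))\le\delta(n)\rho^{n+2}S(B_\rho(y))+C_0\qquad\text{whenever }B_\rho(y)\subset B_1,
\]
then $S(B_{1/2})\le C(n)C_0$.
\end{lemma}

For the rest of this section, $6\le n\le9$. We write $x=e^s\theta$ and work on the cylinder $\mathcal C=\RR\times\mathbb S^{n-1}$ with measure $ds\,d\theta$. The symbols $\nabla$, $\operatorname{div}$, and $\Delta_\theta$ refer to the sphere. Fix parameters $b,m\ge0$.

For a pair $\Theta=(\xi,Y)$ consisting of a function and a vector field tangent to the sphere, define
\[
 \cH(\Theta)=\int_{\mathcal C}|\partial_s\Theta|^2+q^2|\Theta|^2+|\nabla\xi+bY|^2+|\nabla Y-b\xi\,\mathrm{Id}|^2.
\]
This is equivalent to the squared $H^1(\mathcal C)$ norm. We denote its bilinear form by $\cH$ too. The associated operator is
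\[
 \mathsf H(\xi,Y)=\begin{pmatrix}(-\partial_s^2-\Delta_\theta+q^2+(n-1)b^2)\xi-2b\operatorname{div}Y\\(-\partial_s^2+\nabla^*\nabla+q^2+b^2)Y+2b\nabla\xi\end{pmatrix}.
\]

\begin{lemma}\label{lem:kato}
If $\Theta\in H^1(\mathcal C)$ vanishes for $s\ge s_0$, where $s_0<0$, then
\[
 \int_{\mathcal C}e^{2s}V|\Theta|^2\le\cH(\Theta).
\]
\end{lemma}

\begin{proof}
For a unit vector $e$ tangent to the sphere,
\[
 \tfrac12\nabla_e|\Theta|^2=\xi(\nabla_e\xi+bY\cdot e)+Y\cdot(\nabla_eY-b\xi e).
\]
Hence $|\nabla|\Theta||^2\le|\nabla\xi+bY|^2+|\nabla Y-b\xi\,\mathrm{Id}|^2$. By density, we may assume that $\Theta$ has compact support. The claim then follows from
\[
 0\le Q_u(e^{-qs}|\Theta|)=\int_{\mathcal C}(\partial_s|\Theta|)^2+|\nabla|\Theta||^2+(q^2-e^{2s}V)|\Theta|^2.\qedhere
\]
\end{proof}

For a function $v$, put $\mathcal Ev=-e^{2s}\Delta v=-(v_{ss}+2qv_s+\Delta_\theta v)$ and
\[
 \bG v=(v_s,m\nabla v),\qquad\bF v=e^{2s}\bG(-\Delta v)=\bigl((\partial_s-2)\mathcal Ev,\,m\nabla\mathcal Ev\bigr).
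\]
Differentiating \eqref{pde} gives
\begin{equation}\label{jacobi}
 \bF u=e^{2s}V\,\bG u.
\end{equation}

For a weight $\eta=\eta(s)$, let $\bN_\eta v=\mathsf H(\eta\bG v)-\eta\bF v$. Bochner's formula on the sphere reads $\nabla^*\nabla\nabla v=-\nabla\Delta_\theta v-2q\nabla v$. Using it, we find that the third derivatives of $v$ cancel:
\[
 \bN_\eta v=\bigl(A_1v_{ss}-A_2\Delta_\theta v+A_3v_s,\ A_4\nabla v_s+A_5\nabla v\bigr),
\]
where
\begin{gather*}
 A_1=(2q-2)\eta-2\eta',\qquad A_2=2(1+bm)\eta,\qquad A_3=(q^2-4q+(n-1)b^2)\eta-\eta'',\\
 A_4=2(mq+b)\eta-2m\eta',\qquad A_5=m\bigl((q^2-2q+b^2)\eta-\eta''\bigr).
\end{gather*}
Set $\cB_\eta(v,\Psi)=\int_{\mathcal C}\bN_\eta v\cdot\Psi$ and $\cQ_\eta(v)=\cB_\eta(v,\eta\bG v)$. In all our applications the integrands decay at both ends of $\mathcal C$. With $\Psi=(\psi,Y)$, integration by parts gives
\begin{align}
 \cB_\eta(v,\Psi)&=\int_{\mathcal C}v_s\bigl(A_3\psi-(A_1\psi)_s\bigr)+\nabla v\cdot\bigl(A_2\nabla\psi+A_5Y-(A_4Y)_s\bigr),\label{B}\\
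 \cQ_\eta(v)&=\int_{\mathcal C}\bigl(A_3\eta-\tfrac12(A_1\eta)'\bigr)v_s^2+\bigl(mA_5\eta-\tfrac12(A_2\eta+mA_4\eta)'\bigr)|\nabla v|^2.\label{Q}
\end{align}
Only first derivatives of $v$ appear in these two formulas.

\subsection{Energy decay estimates}

Let $\{Y_j\}$ be an orthonormal basis of spherical harmonics, with $-\Delta_\theta Y_j=\lambda_jY_j$. Thus $\lambda_j=0$, $\lambda_j=n-1$, or $\lambda_j\ge2n$. Fix $\alpha$, and put $\eta_0=e^{-\alpha s}$, $\tau=\alpha+i\omega$, and $X=\omega^2$.

Take $v=e^{\tau s}Y_j$ and $\lambda=\lambda_j$. In the orthonormal frame $(Y_j,0)$, $(0,\nabla Y_j/\sqrt\lambda)$, the pairs $\eta_0\bG v$ and $\eta_0\bF v$ have coordinates $e^{i\omega s}\mathbf g$ and $e^{i\omega s}E\mathbf h$, where
\[
 \mathbf g=(\tau,m\sqrt\lambda),\qquad\mathbf h=(\tau-2,m\sqrt\lambda),\qquad E=\lambda-\tau(\tau+2q).
\]
The operator $\mathsf H$ acts on these coordinates by the positive definite matrix
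\[
 H=\begin{pmatrix}H_0&2b\sqrt\lambda\\2b\sqrt\lambda&H_1\end{pmatrix},\qquad
 \begin{aligned}H_0&=\lambda+X+q^2+(n-1)b^2,\\H_1&=\lambda+X+q^2-2q+b^2.\end{aligned}
\]
When $\lambda=0$, only the first coordinate is present. The symbol of $\bN_{\eta_0}$ is $\mathbf n=H\mathbf g-E\mathbf h$. We define
\begin{equation}\label{sigma}
 \sigma(\lambda,\omega)=\operatorname{Re}(\mathbf n\cdot\ol{\mathbf g})-\mathbf n\cdot H^{-1}\ol{\mathbf n}
 =\operatorname{Re}(E\,\mathbf h\cdot\ol{\mathbf g})-|E|^2\,\mathbf h\cdot H^{-1}\ol{\mathbf h}.
\end{equation}

Fix a smooth cutoff $\chi(s)$ equal to one for $r\le1/4$ and to zero for $r\ge1/2$. The following inequality is the core of the paper.

\begin{proposition}\label{prop:key}
Assume $V\ge-1$ and one of the following:
\begin{enumerate}
\item[(i)] $0<\alpha<1$ and $P=0$;
\item[(ii)] $1<\alpha<3/2$, $P=Du(0)$, and $(n-1)m^2=3-2\alpha$.
\end{enumerate}
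Put $v=u-u(0)-P\cdot x$ and $\tilde v=\chi v+(1-\chi)v_A$, where $v_A$ is the mean of $v$ on $A=B_{1/2}\setminus B_{1/4}$. Let $\hat v_j(\omega)$ be the unitary Fourier transform in $s$ of $\int_{\mathbb S^{n-1}}\eta_0\tilde vY_j$. Then
\[
 -\sum_j\int_\RR\sigma(\lambda_j,\omega)|\hat v_j(\omega)|^2\,d\omega\le C\bigl(J+|P|^2\bigr),\qquad J:=\int_{B_1}|Dv|^2r^{2-a}\,dx,
\]
with $C=C(n,\alpha,b,m)$.
\end{proposition}

\begin{proof}
As $s\to-\infty$, the function $v$ and its first two derivatives on $\mathcal C$ are $O(e^s)$ in case (i) and $O(e^{2s})$ in case (ii). Hence $\eta_0\tilde v\in H^2(\mathcal C)$. By Poincar\'e's inequality on $A$,
\begin{equation}\label{J}
 \int_{\mathcal C}e^{2s}\eta_0^2\bigl(\tilde v_s^2+|\nabla\tilde v|^2\bigr)\le CJ.
\end{equation}

\emph{Step 1: the corrector.} Let $\Psi_0\in H^1(\mathcal C)$ solve $\mathsf H\Psi_0=\bN_{\eta_0}\tilde v$. By Plancherel's theorem and \eqref{sigma},
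\begin{equation}\label{planch}
 \cQ_{\eta_0}(\tilde v)-\cH(\Psi_0)=\sum_j\int_\RR\sigma(\lambda_j,\omega)|\hat v_j|^2\,d\omega.
\end{equation}
Put $\varrho=e^{\min\{s,0\}}$. Testing the equation with $\varrho^2\Psi_0$, and using \eqref{B} and \eqref{J}, we get
\[
 \cH(\varrho\Psi_0)=\cB_{\eta_0}(\tilde v,\varrho^2\Psi_0)+\int_{\mathcal C}(\varrho')^2|\Psi_0|^2\le CJ^{1/2}\cH(\varrho\Psi_0)^{1/2}+q^{-2}\cH(\varrho\Psi_0).
\]
Since $q\ge2$, it follows that $\cH(\varrho\Psi_0)\le CJ$.

Let $\eta=\chi\eta_0$ and $\Psi=\chi_1\Psi_0$, where $\chi_1(s)$ is a cutoff equal to one for $r\le1/2$ and to zero for $r\ge3/4$. The last bound gives
\begin{equation}\label{loc1}
 \cH(\Psi)\le\cH(\Psi_0)+CJ,\qquad\int_{\mathcal C}e^{2s}|\Psi|^2\le CJ.
\end{equation}
The integrands in \eqref{B} and \eqref{Q} for $(\eta,v,\Psi)$ and for $(\eta_0,\tilde v,\Psi_0)$ agree where $r\le1/4$, and vanish where $r\ge1/2$. Also $\cB_{\eta_0}(\tilde v,\Psi_0)=\cH(\Psi_0)$. Therefore
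\begin{equation}\label{loc2}
 |\cQ_\eta(v)-\cQ_{\eta_0}(\tilde v)|+|\cB_\eta(v,\Psi)-\cH(\Psi_0)|\le CJ.
\end{equation}

\emph{Step 2: stability.} Put $\ell=P\cdot x$, $\Theta=\eta\bG v-\Psi$, and $Z=\eta\bG u$. Since $\ell$ is harmonic, \eqref{jacobi} gives $e^{2s}VZ=\eta\bF v$. We have $|\Theta|^2=Z\cdot(2\Theta-Z)+|Z-\Theta|^2$ and $V\ge-1$. Hence
\[
 e^{2s}V|\Theta|^2\ge\eta\bF v\cdot(\eta\bG v-2\Psi-\eta\bG\ell)-e^{2s}|\Psi+\eta\bG\ell|^2.
\]
All these terms are integrable, because $\alpha<2$. We integrate, apply Lemma~\ref{lem:kato}, and expand $\cH(\Theta)$. Using \eqref{loc1} for the last term, we obtain
\begin{equation}\label{stab}
 0\le\cQ_\eta(v)-2\cB_\eta(v,\Psi)+\cH(\Psi)+\int_{\mathcal C}\eta^2\bF v\cdot\bG\ell+C(J+|P|^2).
\end{equation}

\emph{Step 3: the linear part.} The integral in \eqref{stab} vanishes in case (i). In case (ii), put $\phi=-\Delta v=f(u)$, which is bounded. Since $(n-1)m^2=3-2\alpha>0$, integration by parts gives
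\begin{align*}
 \int_{\mathcal C}\eta^2\bF v\cdot\bG\ell&=\int_{\mathcal C}\chi^2e^{(3-2\alpha)s}\bigl(\phi_s\,P\cdot\theta+m^2\nabla\phi\cdot\nabla(P\cdot\theta)\bigr)\\
 &=\int_{\mathcal C}(\chi^2)'e^{(3-2\alpha)s}(P\cdot\theta)\,\Delta v.
\end{align*}
The last integrand is supported in $\ol A$, so one more integration by parts bounds the integral by $C|P|J^{1/2}$. The proposition now follows from \eqref{planch}--\eqref{stab}.
\end{proof}

We next determine the sign of the symbol.

\begin{lemma}\label{lem:symbol}
There are $\gamma\in(0,1/4)$ and $c>0$ with the following property. For each $6\le n\le9$ and $\alpha=\alpha_n$, one can choose $b,m\ge0$ so that, for all $j$ and $\omega$:
\begin{enumerate}
\item[(i)] if $n=7,8,9$, then $\sigma(\lambda_j,\omega)\le-c\lambda_j$;
\item[(ii)] if $n=6$, then $5m^2=3-2\alpha$ and $\sigma(\lambda_j,\omega)\le-c(\lambda_j+|\tau|^2)$.
\end{enumerate}
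\end{lemma}

\begin{proof}
For $\lambda=0$, the first expression in \eqref{sigma} gives
\begin{equation}\label{zero}
 \sigma(0,\omega)\le\operatorname{Re}(\mathbf n\cdot\ol{\mathbf g})=\bigl((n-1)b^2-d_n(\alpha)\bigr)|\tau|^2.
\end{equation}
For $\lambda\ge n-1$, write $E=e-ia\omega$ with $e=\lambda+X-\alpha(\alpha+2q)$. The second expression in \eqref{sigma} gives $\sigma=-\cP/\det H$, where
\begin{equation}\label{P}
 \begin{aligned}
 \cP={}&(e^2+a^2X)\bigl[H_1\bigl((2-\alpha)^2+X\bigr)+m^2\lambda H_0+4bm(2-\alpha)\lambda\bigr]\\
 &-\bigl[e(X+\alpha^2-2\alpha+m^2\lambda)+2aX\bigr]\bigl(H_0H_1-4b^2\lambda\bigr).
 \end{aligned}
\end{equation}
The quartic terms cancel, so $\cP$ is a cubic polynomial in $(\lambda,X)$. Also $0<\det H\le C(\lambda+X)^2$.

We start from the following parameters, all of which satisfy $(n-1)b^2=d_n(\alpha)$:
\[
 \begin{array}{c|ccc}
 n&\alpha&b&m\\\hline
 6&1&1/\sqrt5&1/\sqrt5\\
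 7&5/6&\sqrt{5/54}&\sqrt{5/24}\\
 8&5/8&1/8&9/20\\
 9&2\sqrt2-5/2&0&1/\sqrt5
 \end{array}
\]
Put $\mu=\lambda-(n-1)\ge0$ and expand \eqref{P} in $(\mu,X)$. The next table gives the exact coefficients for $n=6$, and the coefficients rounded down for $n=7,8,9$:
\[
 \begin{array}{c|rrrr|rrrrrr}
 n&\mu^3&\mu^2X&\mu X^2&X^3&\mu^2&\mu X&X^2&\mu&X&1\\\hline
 6&1.92&-8.32&5.76&16&9.6&-19.2&48&0&115.2&0\\
 7&1.7&-9.6&10.4&21.7&14&-53&106&22&48&9\\
 8&1.6&-11.1&14.8&27.5&21&-119&198&82&-256&102\\
 9&1.8&-11.3&18.9&32&37&-179&322&261&-690&594
 \end{array}
\]

Consider first the terms of degree three. Since $X(X-\mu/4)^2\ge0$, we have $X^3\ge\mu X^2/2-\mu^2X/16$. Thus these terms are at least $\mu(p_1\mu^2-p_2\mu X+p_3X^2)$, where $(p_1,p_2,p_3)$ equals
\[
 (1.92,\,9.32,\,13.76),\quad(1.7,\,11,\,21.2),\quad(1.6,\,12.9,\,28.5),\quad(1.8,\,13.3,\,34.9)
\]
for $n=6,7,8,9$. In each case $p_2^2<4p_1p_3$, and the coefficient of $X^3$ is positive. Hence the terms of degree three are at least $c(\mu+X)^3$.

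Now consider the terms of lower degree. For $n=6,7$, the quadratic form is positive definite and the other coefficients are nonnegative, with a positive constant term when $n=7$. For $n=8,9$, we view these terms as a quadratic polynomial in $X$. Its discriminant is negative for $\mu\ge0$, because
\begin{align*}
 (119\mu+256)^2&<792\,(21\mu^2+82\mu+102),\\
 (179\mu+690)^2&<1288\,(37\mu^2+261\mu+594),
\end{align*}
and both inequalities hold coefficient by coefficient.

It follows that
\begin{equation}\label{cubic}
 \cP\ge c(\lambda+X)^3
\end{equation}
for $\lambda\ge n-1$ when $n=7,8,9$, and for $\lambda\ge12$ when $n=6$. Together with \eqref{zero}, this proves (i).

For (ii) we perturb the first row of parameters, taking
\[
 \alpha=1+\gamma,\qquad5m^2=3-2\alpha,\qquad5b^2=d_6(\alpha)-\gamma.
\]
By \eqref{zero}, $\sigma(0,\omega)\le-\gamma|\tau|^2$. The coefficients of the cubic $\cP$ are continuous in $\gamma$, so \eqref{cubic} persists for $\lambda\ge12$ if $\gamma$ is small.

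Finally, for $\lambda=5$ we have
\[
 E=(1-\tau)(\tau+5),\qquad\mathbf h\cdot\ol{\mathbf g}=(\tau-2)\ol\tau+3-2\alpha=(1-\ol\tau)(3-\tau).
\]
Both terms in the second expression of \eqref{sigma} therefore contain the factor $|1-\tau|^2=\gamma^2+X$. So $\cP=(\gamma^2+X)R_\gamma(X)$, where $R_\gamma$ is a polynomial of degree at most two whose coefficients are continuous in $\gamma$. The table gives $R_0=16X^2+48X+115.2$. Hence $R_\gamma\ge(1+X)^2$ for small $\gamma$. Fixing such a $\gamma>0$ proves (ii).
\end{proof}

\begin{proposition}\label{prop:decay}
Assume $V\ge-1$. Let $P=Du(0)$ if $n=6$, and $P=0$ if $n=7,8,9$. Then
\[
 |P|^2+\sup_{0<\rho\le1/4}\rho^{2-n-2\alpha_n}\int_{B_\rho}|Du-P|^2\le C(n)\cD.
\]
\end{proposition}

\begin{proof}
Take $\alpha=\alpha_n$ and the parameters of Lemma~\ref{lem:symbol}.

Let $n=7,8,9$. Lemma~\ref{lem:radial} with exponent zero gives $\int_{B_\rho}|Du|^2\le C\rho^{n-2}\cD$. Since $a-2<n-2$, this implies $J\le C\cD$. By Proposition~\ref{prop:key} and Lemma~\ref{lem:symbol}(i),
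\[
 \int_{B_{1/4}}|D_Tu|^2r^{-a}\,dx\le\int_{\mathcal C}\eta_0^2|\nabla\tilde v|^2=\sum_j\int_\RR\lambda_j|\hat v_j|^2\le C\cD.
\]
Since $\alpha_n\le\alpha_n^*$, Lemma~\ref{lem:radial} with $\alpha=\alpha_n$ gives the claim.

Let $n=6$. The integral $I=\int_{B_{1/4}}|Du-P|^2r^{-a}$ is finite, because $u\in C^2$. Proposition~\ref{prop:key} and Lemma~\ref{lem:symbol}(ii) give $I\le C(J+|P|^2)$. For $0<\rho\le1/4$,
\[
 J\le\rho^2I+C(\rho)(\cD+|P|^2),\qquad|P|^2\le C\rho^{2\gamma}I+C(\rho)\cD,
\]
where the second bound follows by averaging over $B_\rho$. Choosing $\rho$ small in the first bound, we get $I\le C(\cD+|P|^2)$. Choosing $\rho$ small in the second, we then get $I+|P|^2\le C\cD$.
\end{proof}

\section{Interior regularity and sharpness}\label{sec3}

\subsection{H\"older and gradient estimates}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The rescaled function $u(y+\rho x)$ is a stable solution with nonlinearity $\rho^2f$. By scaling and covering, it suffices to prove \eqref{main} and \eqref{mainF} when $\Lambda=1$.

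For $6\le n\le9$, we apply Proposition~\ref{prop:decay} at every center. The Morrey--Campanato embedding then gives
\begin{equation}\label{energy}
 \|u-u(0)\|_{C^{\alpha_n}(\ol{B_{1/2}})}\le C\cD^{1/2}.
\end{equation}
For $n\le5$, the same bound follows by regarding $u$ as a function of six variables, which preserves stability.

We now replace $\cD^{1/2}$ by $\|u\|_{L^1}$. By \eqref{energy} and interpolation, for every $\varepsilon>0$,
\[
 \|u\|_{L^\infty(B_{1/2})}\le\varepsilon\cD^{1/2}+C(\varepsilon)\|u\|_{L^1(B_1)}.
\]
Take $0\le\zeta\in C_c^\infty(B_{1/2})$ equal to one on $B_{1/8}$. Then
\[
 \int\zeta|Du|^2=\int\zeta uf(u)+\frac12\int u^2\Delta\zeta.
\]
Lemma~\ref{lem:L1} and Young's inequality therefore give, for every $\delta>0$,
\[
 \int_{B_{1/8}}|Du|^2\le\delta\int_{B_1}|Du|^2+C(\delta)\|u\|_{L^1(B_1)}^2.
\]
Rescaling this inequality to any ball $B_\rho(y)\subset B_1$ yields the hypothesis of Lemma~\ref{lem:simon} for $S(B)=\int_B|Du|^2$. Hence $\|Du\|_{L^2(B_{1/2})}\le C\|u\|_{L^1(B_1)}$. Together with \eqref{energy} and a covering argument, this proves \eqref{main}.

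Let $n\le6$, and put $T=\frac12|Du|^2\,\mathrm{Id}-Du\otimes Du$. Then $D(F(u))=\operatorname{div}T$, and $\|T\|_{C^\gamma(\ol{B_{7/8}})}\le C\|u\|_{L^1(B_1)}^2$ by \eqref{main}. Let $\Gamma$ be the fundamental solution of $\Delta$, and let $\zeta\in C_c^\infty(B_{7/8})$ equal one on $B_{3/4}$. Set
\[
 W=\sum_{i,j}\partial_{ij}\Gamma*(\zeta T_{ij}).
\]
Schauder's estimate gives $\|W\|_{C^\gamma(\ol{B_{3/4}})}\le C\|u\|_{L^1(B_1)}^2$. The function $h=F(u)-W$ is harmonic in $B_{3/4}$, and $Dh=\operatorname{div}(T-W\,\mathrm{Id})$. By the mean value property with a smooth radial kernel, $|Dh|\le C\|u\|_{L^1(B_1)}^2$ in $B_{1/2}$. This proves \eqref{mainF}.

For \eqref{mainL}, put $\rho=\frac14(1+\Lambda)^{-1/2}$ and let $y\in\ol{B_{1/2}}$. After scaling and covering, \eqref{hzz1} holds on $\ol{B_{3/4}}$ with right-hand side $C\cD^{1/2}$. Hence $|u-u(y)|\le C\rho^{\theta_n}\cD^{1/2}$ in $B_\rho(y)$. We apply \eqref{main}, with $\Lambda=1$, to $u(y+\rho x)-u(y)$. This gives
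\[
 [u]_{C^{\alpha_n}(\ol{B_{\rho/2}(y)})}\le C\rho^{\theta_n-\alpha_n}\cD^{1/2},
\]
and also $|Du(y)|\le C\rho^{\theta_n-1}\cD^{1/2}$ if $n\le6$. For pairs of points at distance more than $\rho/2$, we use this gradient bound if $n\le6$, and \eqref{hzz1} if $n\ge7$.
\end{proof}

\subsection{Obstructions and sharpness}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
For (i), let $\alpha=\alpha_n^*$, $\varrho=1+r^2$, and $u=-\varrho^{\alpha/2}$. Then $-\Delta u=f(u)$, where
\[
 f(t)=\alpha(\alpha+n-2)|t|^{1-2/\alpha}+\alpha(2-\alpha)|t|^{1-4/\alpha}\qquad(t\le-1).
\]
We extend $f$ by its tangent line for $t>-1$. It is positive, increasing, and convex. Since $d_n(\alpha)=0$ and $0<2-\alpha\le q$,
\[
 f'(u)=\frac{q^2}\varrho+\frac{(2-\alpha)(4-\alpha)}{\varrho^2}\le\frac{q^2}\varrho+\frac{q(q+2)}{\varrho^2}=-\frac{\Delta\varrho^{-q/2}}{\varrho^{-q/2}}.
\]
The linearized operator thus has a positive supersolution, so $u$ is stable in $\RR^n$. The rescalings $\varepsilon^\alpha u(x/\varepsilon)$ converge uniformly to $-|x|^\alpha$.

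For (ii), take $u_j=j^{-1/2}\tanh(jx_1)$ and $f_j(t)=2j^2t(1-jt^2)$. These solutions are stable because $\partial_1u_j>0$. The stated bounds follow by scaling in $x_1$.
\end{proof}

\section{Convex nonlinearities and stable weak solutions}\label{sec4}

\begin{proof}[Proof of Theorem~\ref{thm:convex}]
By \cite[Thm.\,1.6]{HZZ}, stable weak solutions are locally bounded, hence classical. So we may assume $u\in C^2(\ol{B_1})$. Put
\[
 k=\sup_{B_1}f^-(u),\qquad N=\|u\|_{L^1(B_1)}+k.
\]

\emph{Step 1.} We claim that
\begin{equation}\label{convex1}
 \|u\|_{C^{\alpha_n}(\ol{B_{1/4}})}\le C(n)N.
\end{equation}
Fix a small $r_1=r_1(n)\le1/16$. By Campanato's theorem, it suffices to show that
\begin{equation}\label{camp}
 \inf_\pi\fint_{B_\rho(y)}|u-\pi|\le CN\rho^{\alpha_n}\qquad(y\in\ol{B_{1/4}},\ 0<\rho\le r_1/4),
\end{equation}
where $\pi$ ranges over polynomials of degree less than $\alpha_n$.

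Let $d$ be the largest number in $(0,r_1]$ such that $V\ge-d^{-2}$ in $B_d(y)$. If $d\ge r_1/2$, then \eqref{camp} follows from Theorem~\ref{thm:main}. Otherwise there is $x_0\in B_{2d}(y)$ with $V(x_0)<-(2d)^{-2}$. Put $t_1=u(x_0)$. By convexity,
\[
 f(t)\ge-k+(2d)^{-2}(t_1-t)\qquad\text{for }t\le t_1.
\]
By Kato's inequality, $\phi=(t_1-4kd^2-u)^+$ satisfies $\Delta\phi\ge(2d)^{-2}\phi$. Hence
\[
 \sup_{B_{3/4}}\phi\le C\int_{B_{7/8}}\phi\le Cd^2\int_{B_1}\phi\le Cd^2(t_1^++N).
\]
Averaging $t_1\le4kd^2+u+\phi$ over $B_{3/4}$ gives $t_1^+\le CN$, provided $r_1$ is small. Therefore $u\ge t_1-CNd^2$ in $B_{3/4}$.

On the other hand, $\Delta u\le k$ gives $\fint_{B_R(x_0)}(u-t_1)\le CkR^2$. We combine the last two bounds, with $R=5\rho$, to get
\[
 \fint_{B_\rho(y)}|u-t_1|\le CN\rho^2\qquad(d/2\le\rho\le r_1).
\]
This proves \eqref{camp} for $\rho\ge d/2$. Theorem~\ref{thm:main}, applied to $u-t_1$ in $B_d(y)$, then gives $[u]_{C^{\alpha_n}(\ol{B_{d/2}(y)})}\le CNd^{2-\alpha_n}$. This proves \eqref{camp} for $\rho<d/2$.

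\emph{Step 2.} We claim that, with $\epsilon=1/(4n+1)$,
\begin{equation}\label{convex2}
 \sup_{B_{1/8}}f^-(u)\le C\|u\|_{L^\infty(B_{1/4})}^{\epsilon}\|u\|_{C^{1/4}(\ol{B_{1/4}})}^{1-\epsilon}.
\end{equation}
By homogeneity, assume that the last norm equals one. Let $x_1\in B_{1/8}$ satisfy $f(u(x_1))<0$. Take $t<u(x_1)$ close to $u(x_1)$, so that $\kappa:=-f(t)>0$, and put $\psi=(u-t)^+$.

Testing the equation with $\psi\zeta^2$ and stability with $\psi\zeta$, we find
\[
 \int\bigl(V\psi-f(u)\bigr)\psi\zeta^2\le\int\psi^2|D\zeta|^2.
\]
By convexity, $V\psi-f(u)\ge\kappa$ on $\{\psi>0\}$. Hence
\[
 \kappa\int\psi\zeta^2\le\int\psi^2|D\zeta|^2.
\]
The H\"older bound on $u$ gives
\[
 \sup_{B_\rho}\psi\le C(R-\rho)^{-n}\Bigl(\int_{B_R}\psi\Bigr)^\epsilon\qquad(1/8\le\rho<R\le1/4).
\]
Let $M_j$ be the integral of $\psi$ over the ball of radius $1/8+2^{-j-3}$. The last two inequalities yield $M_{j+1}\le C^{j+1}\kappa^{-1}M_j^{1+\epsilon}$. Since $\psi(x_1)>0$, the sequence $M_j$ does not tend to zero. De Giorgi's iteration lemma therefore forces $\kappa\le CM_0^\epsilon$. Letting $t\uparrow u(x_1)$ proves \eqref{convex2}.

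\emph{Step 3.} Note that $\alpha_n>1/4$. By \eqref{convex2}, interpolation, and \eqref{convex1}, for every $\delta>0$,
\[
 \sup_{B_{1/8}}f^-(u)\le\delta\sup_{B_1}f^-(u)+C(\delta)\|u\|_{L^1(B_1)}.
\]
After rescaling, Lemma~\ref{lem:simon} applies to $S(B)=\sup_Bf^-(u)$. It gives $\sup_{B_{1/2}}f^-(u)\le C\|u\|_{L^1(B_1)}$. The theorem follows from \eqref{convex1} by scaling and covering.
\end{proof}

\section{The MEMS problem and Liouville-type theorems}\label{sec5}

\begin{proof}[Proof of Theorem~\ref{thm:mems}]
(i) After a slight dilation, $\sup u<1$. We may then modify $f$ outside the range of $u$ so that it is nondecreasing on $\RR$, and apply Theorem~\ref{thm:main} with $\Lambda=0$.

Since $f\ge0$, testing the equation with a cutoff gives $\int_{B_{1/2}}f(u)\le C\|u\|_{L^1(B_1)}$. Hence some $x_0\in B_{1/2}$ satisfies $u(x_0)+f(u(x_0))\le C\|u\|_{L^1(B_1)}$. As $f$ is nondecreasing,
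\[
 F(u(x_0))\le u(x_0)f(u(x_0))\le C\|u\|_{L^1(B_1)}^2.
\]
The claim follows from \eqref{mainF}.

(ii) The extremal solution is the increasing limit of classical stable solutions $0\le u_\lambda<1$ as $\lambda\uparrow\lambda^*$; see \cite{BC}. For $n\le9$ and nonnegative, nondecreasing, convex nonlinearities, \cite[Thm.\,1.5]{CFRS} bounds a global H\"older norm of $u_\lambda$ by $C(\Omega)\|u_\lambda\|_{L^1(\Omega)}$. It applies here after extending $f$ by a constant for $t<0$ and linearly beyond $\max u_\lambda$.

Thus $u_\lambda\le1/2$ in a neighborhood of $\partial\Omega$ that does not depend on $\lambda$. Outside this neighborhood, part (i) gives $\lambda F(u_\lambda)\le C(\Omega)$. Letting $\lambda\uparrow\lambda^*$ and using $F(1^-)=\infty$, we obtain $\sup_\Omega u^*<1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:liouville}]
We apply Theorem~\ref{thm:main} with $\Lambda=0$, or Theorem~\ref{thm:convex}, to $u(Rx)$. This gives
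\[
 [u]_{C^{\alpha_n}(\ol{B_{R/2}})}\le C(n)R^{-\alpha_n}\fint_{B_R}|u|\longrightarrow0\qquad\text{as }R\to\infty.
\]
So $Du$ is constant if $n\le6$, and $u$ is constant if $n\ge7$. For $n=9$, the entire solution in the proof of Theorem~\ref{thm:sharp}(i) grows exactly like $|x|^{\alpha_9}$.
\end{proof}

\end{document}
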